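\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\Sp{{\mathbb S}}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\OO{{\mathcal O}}
\newcommand\TT{{\mathcal T}}
\newcommand\VV{{\mathcal V}}
\newcommand\sfd{{\mathsf d}}
\newcommand\sfe{{\mathsf e}}
\newcommand\sfi{{\mathsf i}}
\newcommand\sfj{{\mathsf j}}
\newcommand\sfs{{\mathsf s}}
\newcommand\one{{\mathbf 1}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,{\mathrm d}}
\newcommand\dist{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theo]{Remarks}

\begin{document}

\title[Entropic observability and exponential $H$-theorem]{Entropic Observability and Unconditional Exponential $H$-Theorem for a Gas of $N$ Particles}
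\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles that fly freely in the torus and undergo random hard sphere collisions within a fixed, arbitrarily short, range. We prove that the relative entropy per particle decays exponentially fast, at a rate independent of $N$, down to $O(\log N/N)$. The initial law is any symmetric law with density at most $e^{\alpha N}$, where $\alpha$ is arbitrary. Nothing is assumed at positive times.

The main new tool is an observability estimate, uniform in $N$: the entropy produced by the gas controls the entropy that a pair of particles would produce along its whole free flight.

In the limit $N\to\infty$ we obtain the exponential $H$-theorem for the spatially inhomogeneous Boltzmann equation with mollified collisions, for all data with finite entropy and fourth moment, without a priori bounds.
\end{abstract}

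\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem at hand}

Let $\T^3=\R^3/\mathbb Z^3$, and let $\beta\in C(\T^3)$ be even, non-negative and not identically zero. The main case is that of a function supported in a small ball. The measures ${\rm d}x$ on $\T^3$ and ${\rm d}\omega$ on $\Sp^2$ have mass one. A collision with parameter $\omega'\in\Sp^2$ sends two particles $z=(x,v)$, $z_*=(x_*,v_*)$ to $z'=(x,v')$, $z'_*=(x_*,v'_*)$, where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\,\omega',\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\,\omega'.
\]
We set
\[
W(z,z_*):=\beta(x-x_*)\,|v-v_*|,\qquad \Pi g(z,z_*):=\int_{\Sp^2}g(z',z'_*)\dd\omega'.
\]

Consider $N$ particles $Z=(z_1,\dots,z_N)$ in free flight, in which the pair $\{i,j\}$ collides at rate $W(z_i,z_j)/(N-1)$ with a uniform $\omega'$. This process preserves the manifold
\[
\Omega_N:=\Big\{Z:\ \sum x_i=0,\ \sum v_i=0,\ \sum|v_i|^2=3N\Big\}
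\]
and its uniform probability measure $\sigma$. Other values of the three sums, with positive temperature, are reduced to these by a Galilean transformation and a change of the time unit. The density $F_t=P_tF_0$ of the law with respect to $\sigma$ solves
\begin{equation}\label{eq:master}
\partial_tF+\sum_iv_i\cdot\nabla_{x_i}F=\frac1{N-1}\sum_{i<j}W(z_i,z_j)\,(\Pi_{ij}F-F).
\end{equation}
The mean-field limit is the Boltzmann equation for hard spheres with collisions mollified in space,
\begin{equation}\label{eq:boltz}
\partial_tf+v\cdot\nabla_xf=\iint W(z,z_*)\,\big[f(z')f(z'_*)-f(z)f(z_*)\big]\dd\omega'\dd z_*.
\end{equation}
Write $H(F):=\int F\log F\dd\sigma$. We answer the following question:
\begin{center}
\emph{Does the entropy per particle $H(F_t)/N$ relax exponentially fast, far from equilibrium, on a time scale independent of $N$?}
\end{center}

\subsection{Motivation}

The question joins two lines of work.

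The first concerns the time scale in the $H$-theorem. Cercignani's linear inequality between entropy and entropy production is false for hard spheres \cite{BC}. Exponential relaxation was nevertheless obtained, with the optimal rate, by Mouhot \cite{Mou} for homogeneous solutions and by Gualdani, Mischler and Mouhot \cite{GMM} in the torus. The latter result builds on \cite{DV} and is conditional: the solution must stay bounded for all times in Sobolev and moment norms of high order. Criteria requiring less information have appeared recently \cite{HJKLP,Lee}. For general large data, even uniqueness is reported to fail \cite{OAI}. Mollifying the collisions, as Morgenstern \cite{Mor} and Povzner \cite{Po} did, restores a good Cauchy theory, and such equations are limits of stochastic particle systems \cite{LP,GrM}. The obstacles to relaxation remain. A particle in a vacuum region does not collide, collisions do not act on positions, and the flow has no smoothing effect.

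The second line is Kac's program \cite{Kac}, which asks that the relaxation of the kinetic equation be deduced from estimates on the particle system that are uniform in $N$. For the systems without positions, a uniform spectral gap was proved by Janvresse \cite{Ja} and, for hard spheres, by Carlen, Carvalho and Loss \cite{CCL}. A macroscopic perturbation has an exponentially large $L^2$ norm, so the gap only gives a relaxation time $O(N)$. Entropy scales correctly, but linear entropy production bounds degenerate as $N\to\infty$ \cite{CCLLV,Ei,GWX}; see \cite{CCE} for inequalities under additional conditions. The closest result to ours is that of Mischler and Mouhot \cite{MM}. For chaotic data they obtain relaxation estimates independent of $N$, though not exponential, in Wasserstein distance for hard spheres and in entropy for Maxwell molecules. All these works are spatially homogeneous.

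\subsection{Main results}

The paper is organized as follows.

\smallskip\noindent\emph{Section~\ref{sec:obs}.} We prove the observability estimate (Theorem~\ref{theo:obs}). It is the source of hypocoercivity, and it requires no regularity.

\smallskip\noindent\emph{Section~\ref{sec:weak}.} We deduce that the gas fills the vacuum and that energy does not remain at large velocities (Proposition~\ref{prop:weak}).

\smallskip\noindent\emph{Section~\ref{sec:two}.} We prove an inequality of Cercignani type for two correlated particles (Proposition~\ref{prop:two}).

\smallskip\noindent\emph{Section~\ref{sec:main}.} We apply it to the conditional laws obtained by revealing the particles one at a time. This proves the two statements below.

\begin{theo}[Exponential $H$-theorem, uniformly in $N$]\label{theo:main}
For every $\alpha>0$ there are $\lambda,C>0$, depending only on $\alpha$ and $\beta$, such that for every $N\ge2$ and every symmetric probability density $F_0\le e^{\alpha N}$ on $\Omega_N$, the solution of \eqref{eq:master} satisfies
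\begin{equation}\label{eq:main}
\forall\,t\ge0,\qquad H(F_t)\le2\,e^{-\lambda t}H(F_0)+C\log N.
\end{equation}
\end{theo}

Let $\mu(z):=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $H(f|\mu):=\int f\log(f/\mu)\dd z$.

\begin{cor}[The nonlinear equation]\label{cor:nl}
Let $f_0$ be a probability density on $\T^3\times\R^3$ with $\int f_0\,v=0$, $\int f_0|v|^2=3$, $\int f_0|v|^4<\infty$ and $H(f_0|\mu)<\infty$. The unique solution of \eqref{eq:boltz} whose fourth moment is locally integrable in time satisfies
\[
\forall\,t\ge0,\qquad H(f_t|\mu)\le C\,e^{-\lambda t}H(f_0|\mu).
\]
Here $\lambda>0$ depends only on $\beta$, and $C$ depends only on $\beta$ and on an upper bound for $H(f_0|\mu)$.
\end{cor}

\begin{rems}
\begin{enumerate}
\item The data in Theorem~\ref{theo:main} need not be chaotic or smooth, and no moment bound beyond the energy is assumed. One may take the uniform law on any symmetric set of measure at least $e^{-\alpha N}$, for instance with all particles in one corner of the torus.
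\item For short range kernels, neither the bound on $F_0$ nor the remainder in \eqref{eq:main} can be dropped (Subsection~\ref{sec:sharp}). We do not claim that $\log N$ is the optimal size of the remainder.
\item Unlike those of \cite{GMM}, our constants are not explicit, because two steps use compactness. We have no control of them as $\beta$ tends to a Dirac mass. The unconditional problem for the classical Boltzmann equation is therefore not solved here.
\end{enumerate}
\end{rems}

\subsection{Origin of the methods}

The link between decay of a damped flow and observability of the undamped one is classical in Hilbert spaces \cite{Ha}, and it was used for linear Boltzmann equations in \cite{HL}. Revealing particles one at a time is the martingale method of Lu and Yau \cite{LY}. That this makes the next two particles almost independent is the pinning lemma of \cite{Mon,RT}. Our passage from $L^p$ improving bounds to entropy inequalities follows the duality of \cite{CC}. Lemma~\ref{lem:sphere} is a known type of estimate, cf.\ \cite{Ob}. Povzner inequalities close to the energy level appear in \cite{MW}, and the contradiction argument of Lemma~\ref{lem:hell} is in the manner of Guo \cite{Guo}.

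Besides textbook inequalities, we use the Carleman representation and the following two facts.
\begin{itemize}
\item If $\varphi\in L^2(\mu\dd v)$ satisfies $\varphi(v)+\varphi(v_*)=\varphi(v')+\varphi(v'_*)$ a.e., then $\varphi\in\operatorname{Span}\{1,v,|v|^2\}$; see \cite[Chapter~3]{CIP}.
\item If $a_j\rightharpoonup0$ in $L^2(\T^3\times\R^3)$ and $\varphi\in C_c(\R^3)$, then $\int a_j(x-tv,v)\varphi(v)\dd v\to0$ in $L^2_{\rm loc}(\R\times\T^3)$; see \cite{GLPS}.
\end{itemize}

\section{Entropy production along free flights}\label{sec:obs}

\subsection{Notation and definitions}

The constants $c,C>0$ depend only on $\beta$, unless a subscript or the text says otherwise. The function $\Phi(a|b):=a\log(a/b)-a+b$ is jointly convex and homogeneous of degree one. It satisfies
\begin{equation}\label{eq:Phi}
(\sqrt a-\sqrt b)^2\le\Phi(a|b),\qquad a\,|\log(a/b)|\le\Phi(a|b)+a.
\end{equation}
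If $E$ is a conditional expectation and $EG=G$, then
\begin{equation}\label{eq:pyth}
E\,\Phi(F|G)=E\,\Phi(F|EF)+\Phi(EF|G).
\end{equation}

The semigroup $P_t$ preserves symmetry and upper bounds, and $H(F_t)$ is non-increasing. For symmetric data the $H$-theorem gives $\int_0^\infty D(F_t)\dd t\le H(F_0)$, where
\begin{equation}\label{eq:D}
D(F):=\frac N4\iint W\,(F-F')\log\frac F{F'}\dd\omega'\dd\sigma\ \ge\ \frac N2\int W\,\Phi(F|\Pi F)\dd\sigma.
\end{equation}
Here $W$, $\Pi$ and the prime refer to any fixed pair of particles.

The \emph{fibre} of a pair $(z,z_*)$ is the set of pairs with the same values of $x+x_*$, $v+v_*$ and $|v-v_*|$. We parametrize it by $(x,\omega)\in\T^3\times\Sp^2$, where $\omega=(v-v_*)/|v-v_*|$. The measures ${\rm d}z\dd z_*$, $\mu\otimes\mu$ and $\sigma$ all induce ${\rm d}x\dd\omega$ on the fibres. We write $\bar g$ for the average of $g$ over the fibre. The weight $w:=(1+|v|^2+|v_*|^2)^{1/2}$ is constant on fibres.

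For $t\ge0$ put $\ell:=t|v-v_*|/2$ and
\[
\Pi^tg(x,\omega):=\int_{\Sp^2}g(x+\ell\omega-\ell\omega',\omega')\dd\omega',\qquad W^t:=\beta(x-x_*+2\ell\omega)\,|v-v_*|.
\]
Thus $\Pi^t$ lets the pair fly for a time $t$, collide, and fly backwards for a time $t$. On each fibre, $\Pi^t$ is the conditional expectation given $x+\ell\omega$, and $W^t$ is a function of $x+\ell\omega$. With a constant $\kappa\ge1$ to be fixed in Theorem~\ref{theo:obs}, we set
\[
k:=e^{-\kappa wt}\,W^t,\qquad\text{so that}\qquad\int_0^\infty k\dd t\le C.
\]

\begin{defin}[Delayed entropy production]
For a function $g\ge0$ of two particles,
\[
\sfd(g):=\int_0^\infty\!\!\int k\,\Phi(g|\Pi^tg)\dd z\dd z_*\dd t.
\]
For a symmetric density $F$ on $\Omega_N$, let $F_{[n]}$ be its conditional expectation under $\sigma$ given $z_1,\dots,z_n$. For $0\le n\le N-2$,
\[
\sfd_n(F):=\int_0^\infty\!\!\int k\,\Phi(F_{[n+2]}|\Pi^tF_{[n+2]})\dd\sigma\dd t,
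\]
where $k$ and $\Pi^t$ refer to the pair $(z_{n+1},z_{n+2})$.
\end{defin}

By symmetry and Jensen's inequality, $\sfd_n$ is non-decreasing in $n$.

\subsection{The observability estimate}

\begin{theo}[Entropic observability]\label{theo:obs}
There is $\kappa\ge1$, depending only on $\|\beta\|_\infty$, such that for every $N\ge2$ and every bounded symmetric probability density $F_0$,
\[
\int_0^\infty\sum_{n=0}^{N-2}\sfd_n(F_s)\dd s\le4H(F_0).
\]
\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:obs}]
We treat even and odd $n$ separately, and bound each sum by $2H(F_0)$. So let $n$ range over one parity class. The pairs $(z_{n+1},z_{n+2})$ are then disjoint. We label them by $n$ and call their weights $w_n$.

\smallskip\noindent\emph{Step 1. A marked process.}
Initially all these pairs are declared \emph{alive}. A pair dies as soon as one of its members collides. We add fictitious deaths, which do not affect the particles, in order to make the death rates explicit.

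Since $\sum|v_j|\le\sqrt3N$, there is a constant $\kappa_1$ with the following two properties.
\begin{itemize}
\item For a living pair $n$, the collisions inside it or with particles belonging to no living pair have total rate at most $\kappa_1w_n$.
\item For two living pairs $n\ne p$, the collisions between their members have total rate at most $\kappa_1(w_n+w_p)/N$.
\end{itemize}
We add fictitious single deaths and fictitious joint deaths at the complementary rates. Then $n$ dies alone at rate exactly $\kappa_1w_n$, and $n,p$ die together at rate exactly $\kappa_1(w_n+w_p)/N$. Let $S_t$ be the set of living pairs. The construction has two consequences.
\begin{itemize}
\item[(a)] The probability $\pi_S(Z):=\PP(S_t=S\,|\,Z_0=Z)$ depends on $Z$ only through the weights $w_n$. Since $\sum w_n\le CN$, we have $\sum_{S\ni n}\pi_S\ge e^{-\kappa_2w_nt}$ for a constant $\kappa_2$.
\item[(b)] On the event $\{n\in S_t\}$, the joint sub-probability law of $S_t$ and of the other $N-2$ particles does not depend on the initial location of the pair $n$ in its fibre.
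\end{itemize}
Indeed, while $n$ is alive, that location enters neither the rate of any event in which $n$ takes no part, nor the total rate of the events which kill $n$.

\smallskip\noindent\emph{Step 2. Comparison at a fixed delay.}
Fix $t,a>0$ and a bounded symmetric probability density $F$. Let $E^t_n$ act on the pair $n$ as $\Pi^t$ on $\{W^t>a\}$, and as the identity elsewhere. For fixed $t$ these are commuting conditional expectations. Put $E^t_S:=\prod_{n\in S}E^t_n$ and $G:=\big(\prod_nE^0_n\big)P_tF$. By \eqref{eq:pyth}, Jensen's inequality and symmetry,
\begin{equation}\label{eq:obs1}
\int\Phi(P_tF|G)\dd\sigma\le\sum_n\int\Phi(P_tF|E_n^0P_tF)\dd\sigma\le\frac N2\int_{W>a}\Phi(P_tF|\Pi P_tF)\dd\sigma.
\end{equation}

Run the marked process with $Z_0\sim\sigma$, and set $G_S(Z):=\E[G(Z_t)\,|\,Z_0=Z,\,S_t=S]$. Let $n\in S$. Consider two initial states of this pair in the same fibre, with the same $x+\ell\omega$ and with $W^t>a$. At time $t$ they have the same positions and differ by a collision with $W>a$, which does not change $G$. By (b), $G_S$ takes the same value at both states. Hence $E^t_SG_S=G_S$. Jensen's inequality, (a) and \eqref{eq:pyth} now give
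\begin{equation}\label{eq:obs2}
\begin{split}
H(F)-H(P_tF)+\int\Phi(P_tF|G)\dd\sigma&=\E\,\Phi\big(F(Z_0)\,|\,G(Z_t)\big)\\
&\ge\sum_S\int\pi_S\,\Phi(F|G_S)\dd\sigma\\
&\ge\sum_S\int\pi_S\,\Phi(F|E^t_SF)\dd\sigma.
\end{split}
\end{equation}

\smallskip\noindent\emph{Step 3. Chain rule.}
Let $S(n):=\{p\in S:p>n\}$, and let $B_n$ be the average over the fibres of all pairs $p>n$. It commutes with $E^t_n$, leaves $\pi_S$ fixed, and satisfies $B_nE^t_{S(n)}=B_n$. Therefore
\begin{align*}
\int\pi_S\,\Phi(F|E^t_SF)\dd\sigma&=\sum_{n\in S}\int\pi_S\,\Phi\big(E^t_{S(n)}F\,|\,E^t_nE^t_{S(n)}F\big)\dd\sigma\\
&\ge\sum_{n\in S}\int\pi_S\,\Phi(B_nF|E^t_nB_nF)\dd\sigma.
\end{align*}
We sum over $S$ and use the lower bound in (a). We then apply Jensen's inequality to the conditional expectation given $z_1,\dots,z_{n+2}$, which commutes with $E^t_n$ and absorbs $B_n$. With \eqref{eq:obs1} and \eqref{eq:obs2}, this yields
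\begin{multline*}
\sum_n\int_{W^t>a}e^{-\kappa_2w_nt}\,\Phi(F_{[n+2]}|\Pi^tF_{[n+2]})\dd\sigma\\
\le H(F)-H(P_tF)+\frac N2\int_{W>a}\Phi(P_tF|\Pi P_tF)\dd\sigma.
\end{multline*}

\smallskip\noindent\emph{Step 4. Conclusion.}
Take $F=F_s$, multiply by $e^{-(1+a)t}$, and integrate over $s,t,a>0$. On the left we use
\[
e^{-\kappa_2wt}\int_0^{W^t}e^{-(1+a)t}\dd a\ge W^te^{-\kappa wt},\qquad\kappa:=\kappa_2+1+2\|\beta\|_\infty.
\]
On the right, $\int_0^\infty(H(F_s)-H(F_{s+t}))\dd s\le tH(F_0)$ and $\iint te^{-(1+a)t}\dd a\dd t=1$. In the last term we bound $e^{-(1+a)t}$ by $e^{-t}$. By \eqref{eq:D}, this term contributes at most $\int_0^\infty D(F_s)\dd s\le H(F_0)$.
\end{proof}

\subsection{Estimates on spheres and fibres}

\begin{lem}[Spherical averages]\label{lem:sphere}
Let $u\in\R^3$ and let $r:\R^3\to[0,\infty)$ be measurable. For $\phi,\chi\ge0$ on $\R^3$,
\begin{equation}\label{eq:sph1}
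\iint r(v)\,\phi(v)\,\chi\big(u\pm v/2+r(v)\omega\big)\dd\omega\dd v\le C\|\phi\|_{6/5}\|\chi\|_2.
\end{equation}
For $\phi,\chi\ge0$ on $\T^3$ and $\ell>0$,
\begin{equation}\label{eq:sph2}
\iint\phi(x)\,\chi(x+\ell\omega)\dd\omega\dd x\le C(1+\ell^{-1})\|\phi\|_{6/5}\|\chi\|_2.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:sphere}]
If $\omega,\tilde\omega$ are independent and uniform, then $|r\omega-\tilde r\tilde\omega|^2$ is uniform on an interval of length $4r\tilde r$. The density of $r\omega-\tilde r\tilde\omega$ at $y$ is therefore at most $(8\pi r\tilde r|y|)^{-1}$. Write the left side of \eqref{eq:sph1} as $\int\chi\dd\nu$. Expanding the square, after a mollification, we get
\[
\|\nu\|_2^2\le C\iint\frac{\phi(v)\phi(\tilde v)}{|v-\tilde v|}\dd v\dd\tilde v\le C\|\phi\|_{6/5}^2
\]
by the Hardy--Littlewood--Sobolev inequality. On the torus, the spherical average has the Fourier multiplier $\sin(2\pi\ell|\xi|)/(2\pi\ell|\xi|)$, and \eqref{eq:sph2} follows from $H^1\subset L^6$.
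\end{proof}

For $R\ge1$ we introduce the set of \emph{observable pairs}
\[
\OO_R:=\Big\{w\le R|v-v_*|,\quad\int_0^R\beta(x-x_*+2\ell\omega)\dd\ell\ge\frac1R\Big\}.
\]
Almost every half-line is dense in $\T^3$, so $\OO_R$ increases to a set of full measure.

\begin{lem}\label{lem:fibre}
\begin{itemize}
\item[(i)] If $g\in L^1_{\rm loc}$ and $k\,(g-\Pi^tg)=0$ for a.e. $(t,z,z_*)$, then $g=\bar g$.
\item[(ii)] For $g\ge0$,
\[
\int_{\OO_R}\Phi(g|\bar g)\le C_R\Big(\sfd(g)+\|\sqrt g-\sqrt{\bar g}\|_2^2\Big),
\]
and this inequality holds on each fibre separately.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:fibre}]
We work on one fibre.

(i) There are a ball $U\subset\T^3$ and a function $\phi$ such that $g(x-\ell\omega,\omega)=\phi(\ell,x)$ for a.e. $\ell>0$, $x\in U$ and $\omega$. Then $(\partial_\ell+\omega\cdot\nabla_x)\phi=0$ on $(0,\infty)\times U$ for a.e. $\omega$, so $\phi$ is constant. Almost every half-line meets $U$, so $g$ is constant.

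(ii) We may assume $\bar g=1$ and $w\le R|v-v_*|$. Write $\beta_\ell:=\beta(x-x_*+2\ell\omega)$, $\rho_\ell:=\Pi^tg$ and $\eps:=\int(\sqrt g-1)^2\le2$. For $\ell\le R$ we have $k\dd t\ge c_R\beta_\ell\dd\ell$.

On $\{g\le4\}$ we have $\Phi(g|1)\le C(\sqrt g-1)^2$. Moreover $\int_{g>4}g\le4\eps$. By convexity, $\tilde\rho_\ell:=\rho_\ell\one_{\rho_\ell\ge4}$ also has integral at most $4\eps$. We claim that on $\{g>4\}$, for any $\ell,\ell'$,
\[
\Phi(g|1)\le g\log g\le C\big(\Phi(g|\rho_\ell)+\Phi(g|\rho_{\ell'})+g+Q\big),\qquad Q:=\tilde\rho_\ell^{\,5/6}\tilde\rho_{\ell'}^{\,1/2}.
\]
If $\rho_\ell<4$ or $\rho_{\ell'}<4$, this follows from \eqref{eq:Phi}. Otherwise it follows from \eqref{eq:Phi} and the identity
\[
\tfrac13\log g=\tfrac56\log(g/\rho_\ell)+\tfrac12\log(g/\rho_{\ell'})+\log(Q/g).
\]
By \eqref{eq:sph2}, $\int Q\le C(1+|\ell-\ell'|^{-1})\eps^{4/3}$. We multiply the claim by $\beta_\ell\beta_{\ell'}|\ell-\ell'|$ and integrate over $(\ell,\ell')\in[0,R]^2$ and over $\OO_R\cap\{g>4\}$. Since $\beta$ is bounded, the integral of this factor in $(\ell,\ell')$ is at least $c_R$ on $\OO_R$. This gives (ii).
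\end{proof}

\section{Weak relaxation and large velocities}\label{sec:weak}

\subsection{Conditional laws}

From now on $N$ is large, and we consider densities that satisfy
\begin{itemize}
\item[{\bf(A)}] $F$ is a symmetric probability density, $F\le e^L$, and $3\log N\le L\le\alpha N$.
\end{itemize}
This assumption is preserved by the flow. The symbols $\PP$ and $\E$ now refer to the law $F\sigma$, or $F_t\sigma$. We write $\langle\,\cdot\,\rangle_T$ for the average over $t\in[0,T]$, $\pi_Z:=\frac1N\sum\delta_{z_i}$, and $\dist$ for the bounded Lipschitz distance.

For a symmetric probability density $g$ of two particles, with marginal $f$, set
\[
\sfi(g):=\int\Phi(g|f\otimes f),\qquad\sfj(g):=\iint W\,(g-g')\log\frac g{g'}\dd\omega'\dd z\dd z_*.
\]
For $n\le N-2$, let $G_n$ be the density of $(z_1,\dots,z_n)$ with respect to $\mu^{\otimes n}$, with $G_0=1$. Given $z_1,\dots,z_n$, let $f_n$ be the conditional density of $z_{n+1}$ ($n\le N-3$), and $g_n$ that of $(z_{n+1},z_{n+2})$ ($n\le N-4$). By symmetry, $f_n$ is the conditional density of every $z_i$ with $i>n$. In particular $(f_n)$ is a martingale, and $g_n$ is symmetric with marginal $f_n$. We always write
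\[
m:=N-n,\qquad b_n:=\E\,H(f_n|\mu),\qquad\Lambda_n:=1+\tfrac12\log_+(m/L).
\]

\begin{lem}\label{lem:cond}
Assume {\bf(A)}.
\begin{itemize}
\item[(i)] $G_n\le CN^2F_{[n]}\le e^{2L}$, and
\[
G_{N-2}\ge c\,|v_{N-1}-v_N|\,e^{-(|v_{N-1}|^2+|v_N|^2)/2}\,F_{[N-2]}.
\]
\item[(ii)] $\E\log G_n=b_0+\dots+b_{n-1}$. For $m\ge4$,
\[
\E\,\sfi(g_n)=b_{n+1}-b_n,\qquad\E\,\sfd(g_n)=\sfd_n(F),\qquad\E\,\sfj(g_n)\le4D(F)/N.
\]
\item[(iii)] For $m\ge4$, $H(f_n|\mu)\le2(2L-\log G_n)/m$ and $b_n\le4L/m$.
\item[(iv)] For $s\ge0$, $\E\big[|v_1|^2\one_{|v_1|^2>s}\big]\le C(L/N+e^{-s/8})$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:cond}]
(i) Under $\mu^{\otimes m}$, $m\ge2$, the vector $(\sum v_i,\sum|v_i|^2)$ has the density
\[
p_m(P,E)=(2\pi m)^{-3/2}e^{-|P|^2/2m}\,\chi_{3m-3}(E-|P|^2/m),
\]
where $\chi_d$ is the chi-square density with $d$ degrees of freedom. Hence $G_n=F_{[n]}\,p_m(P,E)/p_N(0,3N)$, where $P,E$ are the sums over the last $m$ particles. We conclude from $p_m\le1$, $p_N(0,3N)\ge cN^{-2}$, and the explicit form of $p_2$.

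(ii) We have $f_n(z_{n+1})/\mu(z_{n+1})=G_{n+1}/G_n$, which gives the first identity. By symmetry,
\[
\sfi(g_n)=\E\big[H(f_{n+1}|\mu)\,|\,z_1,\dots,z_n\big]-H(f_n|\mu).
\]
The marginal densities of $\sigma$ are constant on fibres. The claim on $\sfd$ thus follows by homogeneity, and the claim on $\sfj$ by homogeneity and Jensen's inequality.

(iii) The last display shows that $H(f_n|\mu)$ is a submartingale. Therefore
\[
(m-2)H(f_n|\mu)\le\E\big[\log(G_{N-2}/G_n)\,|\,z_1,\dots,z_n\big]\le2L-\log G_n.
\]
The bound on $b_n$ follows because $\E\log G_n\ge0$.

(iv) By the entropy inequality, the left side is at most $4b_0+4\int_{|v|^2>s}e^{|v|^2/4}\mu$.
\end{proof}

\subsection{A Povzner estimate away from vacuum}

Define
\[
\nu_Z(x):=\frac1N\sum_j\beta(x-x_j)(1-|v_j|)_+,\qquad\nu_0:=\int\beta(x)(1-|v|)_+\,\mu\dd z,
\]
and the \emph{vacuum event} $\VV:=\{\min_x\nu_Z(x)\le\nu_0/2\}$.

\begin{lem}\label{lem:povzner}
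For symmetric data, $T\ge1$ and $r_0,K\ge2$,
\[
\big\langle\E\big[|v_1|^2\one_{|v_1|>Kr_0}\big]\big\rangle_T\le\frac C{\log K}\,\sup_{t\ge0}\E\big[|v_1|^2\one_{|v_1|>r_0/2}\big]+3\,\langle\PP(\VV)\rangle_T.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:povzner}]
For $r\ge2$ let $\psi(v):=(|v|-r)_+^2$, and let $\Delta$ be the average over $\omega'$ of $\psi'+\psi'_*-\psi-\psi_*$. Let $a$ and $b$ be the larger and the smaller of $|v|,|v_*|$. Then $\Delta=0$ if $a\le r/2$.

If $|v|=a$, then $v'$ and $v'_*$ are within distance $b$ of $(v\pm a\omega')/2$, and these vectors have mean length $2a/3$. We also have $|v|^2-2r|v|\le\psi(v)\le|v|^2-2r|v|+r^2$. Conservation of energy thus gives $\Delta\le2r(-a/3+3b+r)$, and so
\[
|v-v_*|\,\Delta\le-\tfrac13\,r\,a^2(1-b)_+\one_{a>r}+C\,r\,a\,(b+r)\one_{a>r/2}.
\]
We use $\frac{\rm d}{{\rm d}t}\E\psi(v_1)=\frac12\E[W\Delta]$ and average over the collision partner. Since $\sum|v_j|\le\sqrt3N$, we obtain
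\[
\frac{\rm d}{{\rm d}t}\E\psi(v_1)\le-c\,r\,\E\big[|v_1|^2\one_{|v_1|>r}\one_{\VV^c}\big]+Cr^2\,\E\big[|v_1|\one_{|v_1|>r/2}\big].
\]
Average over $[0,T]$, divide by $r^2$, and integrate over $r\in[r_0,Kr_0]$. Both $\psi(v)$ and $\int_{r_0}^\infty|v|\one_{|v|>r/2}\dd r$ are at most $2|v|^2\one_{|v|>r_0/2}$. This bounds the contribution of $\VV^c$. By symmetry, $\E[|v_1|^2\one_\VV]=3\PP(\VV)$.
\end{proof}

\subsection{Relaxation of the empirical measure}

For $A\ge1$ we measure the energy at large velocities by
\[
\TT(A):=\sum_{n=0}^{N-1}\E\big[|v_1|^2\one_{|v_1|^2>A\Lambda_n}\big].
\]

\begin{prop}\label{prop:weak}
Let $\alpha,\eps>0$. If $N$ and $T$ are large enough in terms of $\alpha,\eps,\beta$, then every solution whose initial datum satisfies {\bf(A)} obeys
\[
\big\langle\E\dist(\pi_Z,\mu)\big\rangle_T\le\eps,\qquad\langle\TT(A)\rangle_T\le\Big(\frac C{\log A}+\eps\Big)L\quad\text{for all }A\ge128^2.
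\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
\emph{Step 1. Limits are Maxwellian.}
Take any sequence of such solutions with $N,T\to\infty$. The energy is bounded, so along a subsequence the time averaged law of $\pi_Z$ converges to a law $\Gamma$ on probability measures. The time averaged four-particle marginals $\gamma_N$ then converge to $\gamma:=\int f^{\otimes4}\,\Gamma({\rm d}f)$. By Lemma~\ref{lem:cond}(ii)--(iii) their relative entropies are bounded, so the convergence holds weakly in $L^1$.

Theorem~\ref{theo:obs} and the monotonicity of $\sfd_n$ give $\langle\sfd_2\rangle_T\le4\alpha N/((N-3)T)\to0$. By \eqref{eq:Phi} and the Cauchy--Schwarz inequality, $\iint k\,|\gamma_N-\Pi^t\gamma_N|\to0$. Lemma~\ref{lem:fibre}(i) then shows that $\gamma$ is constant on the fibres of $(z_3,z_4)$.

Let $\psi$ be a bounded continuous function of two particles, and put $\varphi:=\psi-\bar\psi$. Then
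\[
\int\Big(\int\varphi\dd(f\otimes f)\Big)^2\Gamma({\rm d}f)=\int\varphi(z_1,z_2)\,\varphi(z_3,z_4)\,\gamma=0.
\]
So for $\Gamma$-a.e. $f$, the measure $f\otimes f$ is invariant under fibre averaging. It follows that $f$ is uniform in $x$, and that $f\otimes f$ is invariant under rotations of $v-v_*$. This invariance is preserved by convolving $f$ with a Gaussian, and the logarithm of the convolution is then a collision invariant. Hence $f$ is a Maxwellian, possibly a Dirac mass in $v$. Its momentum is zero, and its temperature $\theta$ is at most $1$.

\smallskip\noindent\emph{Step 2. The temperature.}
Such Maxwellians give $(1-|v|)_+$ a mean at least as large as $\mu$ does. Hence $\langle\PP(\VV)\rangle_T\to0$. Lemma~\ref{lem:povzner} with $r_0=2$ gives
\[
\limsup\big\langle\E[|v_1|^2\one_{|v_1|>2K}]\big\rangle_T\le C/\log K.
\]
No energy is lost in the limit, so $\theta=1$ a.s. and $\Gamma=\delta_\mu$. This proves the first claim, and also that $\langle\PP(\VV)\rangle_T\to0$ uniformly in the data.

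\smallskip\noindent\emph{Step 3. The tails.}
Under $\sigma$, the first $N-2$ particles have density at most $CN^2$ with respect to $\mu^{\otimes(N-2)}$. Hoeffding's inequality on a finite net of points $x$ gives $\sigma(\VV)\le e^{-2\eta N}$ for some $\eta=\eta(\beta)>0$ and large $N$. If $L\le\eta N$, then $\PP(\VV)\le e^{-\eta N}$ at all times. If $L>\eta N$, we use Step~2. In both cases $3N\langle\PP(\VV)\rangle_T\le\eps L$ for large $N,T$.

Now apply Lemma~\ref{lem:povzner} with $r_0^2=128\Lambda_n$ and $K^2=A/128$. By Lemma~\ref{lem:cond}(iv), the supremum is at most $C(L/N+\min\{1,L^2/m^2\})$. The sum of these bounds over $n$ is at most $CL$.
\end{proof}

\section{An entropy inequality for two particles}\label{sec:two}

\subsection{Statement and strategy}

In this section $g$ is a symmetric probability density of two particles. Its marginal $f$ satisfies $H(f|\mu)<\infty$, and $g_z:=g(z,\cdot)/f(z)$. We write $\sfd,\sfi,\sfj$ for $\sfd(g),\sfi(g),\sfj(g)$, and
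\[
\sfs:=\|\sqrt f-\sqrt\mu\|_2^2\le2,\qquad\sfe=\sfe(f):=\min\{|J|,|J|^2\},\qquad J:=\int(v,|v|^2-3)\,f\dd z.
\]
We often use $\int_{f\ge4\mu}f\le4\sfs$.

\begin{prop}\label{prop:two}
For every $A\ge1$ there are $\delta,C_A>0$ with the following property. If $\dist(f,\mu)\le\delta$, $\Lambda\ge1$ and $e^\Lambda\sfs\le20$, then
\begin{multline*}
H(f|\mu)\le C_A\big(\sfd+\sfj+e^\Lambda\sfi+\sfe\big)\\
+2\int_{|v|^2>A\Lambda}f|v|^2\dd z+2\int_{\dist(g_z,\mu)>\delta}f\log_+f\dd z.
\end{multline*}
\end{prop}

We estimate separately the region where $f/\mu$ is bounded, the peaks of $f$, and the large velocities.

Fix a closed ball $B\subset\T^3$ on which $\beta>0$, and put
\[
\OO:=\{x-x_*\in B,\ w\le4|v-v_*|\}.
\]
Then $\OO\subset\OO_R$ for some $R=R(\beta)$. For every $z$, the section $\{z_*:(z,z_*)\in\OO\}$ contains the product of $x-B$ and a unit ball centred at distance $2$ from the origin, opposite to $v$. Hence there are $\delta_0,q_0>0$ such that, for every probability measure $\pi$ and every $z$,
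\begin{equation}\label{eq:q0}
\dist(\pi,\mu)\le\delta_0\quad\Longrightarrow\quad\pi\{z_*:(z,z_*)\in\OO,\ |v_*|\le3\}\ge q_0.
\end{equation}

\subsection{The Hellinger distance}

\begin{lem}\label{lem:hell}
For every $\theta>0$ there are $\delta,C_\theta>0$ such that $\dist(f,\mu)\le\delta$ implies
\[
\sfs\le C_\theta(\sfd+\sfi+\sfe)+\theta H(f|\mu).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:hell}]
Let $\|\cdot\|_k$ be the norm of $L^2(k\dd t\dd z\dd z_*)$, in which $\Pi^t$ is an orthogonal projection. For $\Psi$ independent of $t$ we have $\|\Psi\|_k\le C\|\Psi\|_2$. Let $\chi:=\one_{|v|\le3}$.

\smallskip\noindent\emph{Step 1. If $a_j\rightharpoonup0$ in $L^2({\rm d}z)$, then $\|\Pi^t(a_j\otimes\chi)\|_k\to0$.}
The region $t>R$ contributes $O(e^{-R})$ to the squared norm. On $\{w>R\}$, only a fraction $O(R^{-2})$ of the directions $\omega'$ gives $|v'_*|\le3$. By the Cauchy--Schwarz inequality this region contributes $O(R^{-2})$.

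In the remaining region we take the positions at time $t$ as variables. Its contribution is at most
\[
C\int_0^R\!\!\int_{\T^3}\big\|\mathcal K\,[v\mapsto a_j(x-tv,v)]\big\|_{L^2(\R^6)}^2\dd x\dd t,\qquad\mathcal Kb:=\one_{w\le R}\,|v-v_*|^{1/2}\,\Pi(b\otimes\chi).
\]
By the Carleman representation, the kernel of $\mathcal K^*\mathcal K$ is bounded by $C\one_{|v|,|v'|\le R}/|v-v'|$, which is square integrable. So $\mathcal K$ is compact. We approximate it by operators of finite rank and apply the averaging lemma.

\smallskip\noindent\emph{Step 2. Strong convergence.}
If the lemma fails, there is a sequence, whose index we omit, with
\[
\dist(f,\mu)\to0,\qquad\sfd+\sfi+\sfe=o(\sfs),\qquad H(f|\mu)\le\sfs/\theta,\qquad\sfs>0.
\]
Write $\sqrt f=\sqrt\mu+\sqrt\sfs\,u$, so that $\|u\|_2=1$. We may assume $u\rightharpoonup u_\infty$. We have
\[
\sqrt{f\otimes f}=\sqrt{\mu\otimes\mu}+\sqrt\sfs\,\Psi,\qquad\Psi:=u\otimes\sqrt f+\sqrt\mu\otimes u.
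\]
By \eqref{eq:Phi}, $\|\sqrt g-\Pi^t\sqrt g\|_k^2\le\|\sqrt g-\sqrt{\Pi^tg}\|_k^2\le\sfd$ and $\|\sqrt g-\sqrt{f\otimes f}\|_2^2\le\sfi$. Hence
\begin{equation}\label{eq:Psi}
\|\Psi-\Pi^t\Psi\|_k\to0.
\end{equation}

Put $a:=u-u_\infty$ and $K:=\int_0^\infty k\dd t$. Testing \eqref{eq:Psi} against $a\otimes\chi$ and using Step~1, we get $\int K\,\Psi\,(a\otimes\chi)\to0$. The kernels $K\,(u_\infty\otimes\chi)$ and $K\,(\sqrt\mu\otimes\chi)$ are square integrable, so the corresponding terms tend to zero. We are left with
\[
\int a(z)^2\Big(\int K(z,z_*)\,\chi_*\sqrt{f_*}\dd z_*\Big)\dd z\to0.
\]
The entropy of $f$ is bounded, so $\int_{f>M}f\le q_0/2$ for some fixed $M$. Also $K\ge c$ on $\OO$. By \eqref{eq:q0}, the inner integral is at least $cq_0/(2\sqrt M)$. Thus $u\to u_\infty$ in $L^2$, and $\|u_\infty\|_2=1$.

\smallskip\noindent\emph{Step 3. The limit vanishes.}
The sequence $f$ is now compact in $L^1$ and tends weakly to $\mu$, so $\sfs\to0$. Let $U:=u_\infty/\sqrt\mu$. By \eqref{eq:Psi} and Lemma~\ref{lem:fibre}(i), $U(z)+U(z_*)$ is constant on fibres. In particular
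\[
U(x+y,v)-U(x,v)=U(x_*,v_*)-U(x_*-y,v_*).
\]
Integrating in $x_*$ shows that $U$ does not depend on $x$. It is then a collision invariant, so $U\in\operatorname{Span}\{1,v,|v|^2\}$.

Where $f>4\mu e^{|v|^2/4}$ we have $\sfs u^2|v|^2\le f|v|^2\le4\Phi(f|\mu)$. We split the complementary region at $|v|^2=R$ and find
\[
\sfs\int u^2|v|^2\le4H(f|\mu)+R\,\sfs+Ce^{-R/8}=o(\sqrt\sfs)\qquad\text{for }R=8\log(1/\sfs).
\]
Since $\sfe=o(\sfs)$, we also have $|J|=o(\sqrt\sfs)$. Therefore
\[
2\sqrt\sfs\int u\,u_\infty=\int(f-\mu)\,U-\sfs\int u^2\,U=o(\sqrt\sfs).
\]
This forces $u_\infty=0$, a contradiction.
\end{proof}

\subsection{The peaks}

\begin{lem}\label{lem:peak}
With $q(z):=\int\one_\OO(z,z_*)\,g_z(z_*)\dd z_*$,
\[
\int q\,f\log_+f\dd z\le C(\sfd+\sfi+\sfe+\sfs).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:peak}]
A fibre which meets $\OO$ does so in a set of measure $|B|$. Let $\hat g$ be the average of $g$ over this set. The function $\mu\otimes\mu$ is constant on fibres, so
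\[
\|\sqrt g-\sqrt{\bar g}\|_2\le2\|\sqrt g-\sqrt{\mu\otimes\mu}\|_2\le2\sqrt\sfi+4\sqrt\sfs.
\]
By \eqref{eq:pyth} and Lemma~\ref{lem:fibre}(ii),
\begin{equation}\label{eq:ghat}
\int_\OO\Phi(g|\hat g)\le\int_\OO\Phi(g|\bar g)\le C(\sfd+\sfi+\sfs).
\end{equation}

Let $(\tilde z,\tilde z_*)$ range over the fibre of $(z,z_*)$, and let tildes denote evaluation at this point. With respect to ${\rm d}z\dd z_*\dd\tilde x\dd\tilde\omega$, consider the densities
\[
P:=\one_\OO\,\tilde\one_\OO\,\frac{g\,\tilde g}{|B|\,\hat g},\qquad Q:=|v-v_*|\,f\,f_*^{5/6}\,(\tilde f\tilde f_*)^{1/4}.
\]
Under $P$, both pairs have the marginal $g\one_\OO$. Let $\Sigma:=\{f(z)\ge1\}$ and $p:=\int_{f\ge1}f\le4\sfs$, so that $\int_\Sigma P\le p$.

We bound $(\tilde f\tilde f_*)^{1/4}$ by $\tilde f^{1/2}+\tilde f_*^{1/2}$, integrate in $x_*$ and $\tilde x$, and apply \eqref{eq:sph1} in $v_*$ for fixed $z$. This gives $\int_\Sigma Q\le Cp$. H\"older's inequality gives $\int f^{11/12}\le C(1+|J|)$, and so $\int_\Sigma ff_*^{11/12}\le C(p+\sfe)$.

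Put $X:=\log(g/ff_*)$ and $Y:=\log(g/\hat g)$. Where $P>0$,
\begin{align*}
\log(Q/P)&=\log(|B||v-v_*|)-X-\tilde Y-\tfrac16\log f_*+\tfrac14\log(\tilde f\tilde f_*),\\
\log(\tilde f\tilde f_*)&=\log(ff_*)+X-Y+\tilde Y-\tilde X,\\
-\tfrac1{12}\log f_*&=\log\big(ff_*^{11/12}/g\big)+X.
\end{align*}
Since $|v-v_*|\ge1/4$ on $\OO$, these identities imply
\[
\tfrac14\log f\le C+\frac QP+\frac{ff_*^{11/12}}g+2\big(|X|+|Y|+|\tilde X|+|\tilde Y|\big).
\]
We integrate against $P\one_\Sigma$. By \eqref{eq:Phi}, each of $|X|,|\tilde X|$ contributes at most $\sfi+p$, and each of $|Y|,|\tilde Y|$ at most $\int_\OO\Phi(g|\hat g)+p$. We conclude with \eqref{eq:ghat}.
\end{proof}

\subsection{The large velocities}

\begin{lem}\label{lem:tail}
For $\Lambda\ge1$,
\[
\int_{f\ge4\mu}f\,\min\{\log(f/\mu),|v|^2,\Lambda\}\dd z\le C\big(\sfj+e^\Lambda\sfi+\sfs+e^\Lambda\sfs^2\big).
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
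The left side is at most $\Lambda$, so we may assume that $\sfs$ is small. Then, for every $x$, the set
\[
\{z_*:\ x-x_*\in B,\ |v_*|\le1,\ f_*\ge\mu_*/2\}
\]
has $f$-mass at least $c$. Denote the minimum in the statement by $72\,l(z)$. The region $l\le1$ contributes at most $C\sfs$.

It remains to bound the integral of $l\,ff_*$ over the triples $(z,z_*,\omega')$ such that $l(z)>1$, $z_*$ is in the above set, and $|\omega'\cdot v|\le|v|/2$. For these triples, $W\ge c$ and $|v'|,|v'_*|\ge|v|/2-1\ge|v|/3$. We distinguish four cases.
\begin{enumerate}
\item If $g\le ff_*/4$, then $l\,ff_*\le4\Lambda\,\Phi(g|ff_*)$.
\item If $g>ff_*/4$ and $g'\le e^{-l}g$, then $l\,ff_*\le8(g-g')\log(g/g')$.
\item If $g'>e^{-l}ff_*/4$ and $g'\ge4f'f'_*$, then $l\,ff_*\le16\,e^\Lambda\,\Phi(g'|f'f'_*)$.
\item Otherwise $f'f'_*>e^{-l}ff_*/16$.
\end{enumerate}
By the pre-post collisional change of variables, the first three cases contribute at most $C(\sfj+e^\Lambda\sfi)$.

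In the fourth case $f'f'_*/(\mu'\mu'_*)\ge e^{71l}/32\ge16$, so $f'\ge4\mu'$ or $f'_*\ge4\mu'_*$. Moreover $l\,ff_*\le16e^{2l}f'f'_*$, and $2l\le\min\{|v'|^2/4,|v'_*|^2/4,\Lambda\}$. After the same change of variables, this case contributes at most
\[
32\int_{f\ge4\mu}f\dd z\int f\,\min\{e^{|v|^2/4},e^\Lambda\}\dd z\le C\,\sfs\,(1+e^\Lambda\sfs).
\]
In the last step we used $f\le2\mu+2(\sqrt f-\sqrt\mu)^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
On $\{f<4\mu\}$ we have $\Phi(f|\mu)\le C(\sqrt f-\sqrt\mu)^2$. On $\{f\ge4\mu\}$ we have $\Phi(f|\mu)\le f\log(f/\mu)$, and
\[
\log(f/\mu)\le3+\log_+f+A\min\{\log(f/\mu),|v|^2,\Lambda\}+|v|^2\one_{|v|^2>A\Lambda}.
\]
If $\dist(g_z,\mu)\le\delta\le\delta_0$, then $q(z)\ge q_0$ by \eqref{eq:q0}. Lemmas~\ref{lem:peak} and~\ref{lem:tail} therefore give
\[
H(f|\mu)\le CA\big(\sfd+\sfj+e^\Lambda\sfi+\sfe+\sfs\big)+\int_{|v|^2>A\Lambda}f|v|^2+\int_{\dist(g_z,\mu)>\delta}f\log_+f.
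\]
We conclude by Lemma~\ref{lem:hell} with $\theta=1/(2CA)$.
\end{proof}

\section{The exponential $H$-theorem}\label{sec:main}

\subsection{The contraction estimate}

\begin{prop}\label{prop:step}
For every $\alpha>0$ there are $T,N_0,C_\alpha$ such that, if $N\ge N_0$ and $F_0$ satisfies {\bf(A)}, then
\[
H(F_T)\le L/2+C_\alpha\log N.
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
The parameters $A,A'\ge128^2$, the integer $M\ge4$ and $R\ge1$ will be chosen at the end. Let $\delta$ be given by Proposition~\ref{prop:two}, and put $n_0:=N-M$. Steps 1--3 concern any $F$ that satisfies {\bf(A)}.

\smallskip\noindent\emph{Step 1. The first $N-M$ particles.}
Let $\tau$ be the first $n\le n_0$ such that $\dist(f_n,\mu)>\delta$ or $G_n<e^{-L}$, with $\tau=\infty$ if there is none. The sequence $1/G_n$ is a supermartingale, so
\begin{equation}\label{eq:ville}
\PP\big(\min_nG_n<e^{-s}\big)\le e^{-s},\qquad s\ge0.
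\end{equation}
Together with $G_{n_0}\le e^{2L}$, this gives
\begin{align*}
\E\log G_{n_0}&=\sum_{n<n_0}\E\big[\one_{n<\tau}H(f_n|\mu)\big]+\E\big[\one_{\tau<n_0}\log(G_{n_0}/G_\tau)\big]\\
&\le\sum_{n<n_0}\E\big[\one_{n<\tau}H(f_n|\mu)\big]+2L\,\PP(\tau\le n_0)+1.
\end{align*}

On $\{n<\tau\}$, Lemma~\ref{lem:cond}(iii) gives $\|\sqrt{f_n}-\sqrt\mu\|_2^2\le\min\{2,6L/m\}\le20e^{-\Lambda_n}$. So Proposition~\ref{prop:two} applies to $g_n$ with $\Lambda=\Lambda_n$. We have $(g_n)_{z_{n+1}}=f_{n+1}$, and $f_n(z_{n+1})\le G_{n+1}/G_n\le e^{3L}$ on $\{n<\tau\}$. The last term of that proposition therefore contributes at most $6L\,\PP(\tau=n+1)$.

For the mutual informations we use $e^{\Lambda_n}\le e\sqrt m$. By Lemma~\ref{lem:cond}(ii)--(iii), the sum of $\E\,\sfi(g_n)$ over $2^jM<m\le2^{j+1}M$ telescopes and is at most $4L/(2^jM)$. Hence
\[
\sum_{n<n_0}e^{\Lambda_n}\E\,\sfi(g_n)\le CL/\sqrt M.
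\]
Collecting these bounds, we get
\begin{equation}\label{eq:s1}
\begin{split}
\E\log G_{n_0}\le{}&C_A\Big(\sum_n\sfd_n(F)+D(F)+\frac L{\sqrt M}+\sum_{n<n_0}\E\,\sfe(f_n)\Big)\\
&+2\TT(A)+8L\,\PP(\tau\le n_0)+1.
\end{split}
\end{equation}

\smallskip\noindent\emph{Step 2. Sampling errors.}
Let $\pi^m$ be the empirical measure of the last $m$ particles, so that $f_n=\E[\pi^m\,|\,z_1,\dots,z_n]$. Given $\pi_Z$, these particles are a uniform sample without replacement. Hence, for any function $\xi$,
\begin{equation}\label{eq:sample}
\E\Big|\int\xi\dd(\pi^m-\pi_Z)\Big|^2\le\frac1m\,\E|\xi(z_1)|^2.
\end{equation}

We apply this to $\xi=(v,|v|^2\one_{|v|^2\le A'\Lambda_n})$. By Lemma~\ref{lem:cond}(iv) and $\Lambda_nL/N\le\alpha+1$,
\[
\E|\xi(z_1)|^2\le3+C\int_0^{A'\Lambda_n}\big(L/N+e^{-s/8}\big)\dd s\le C_\alpha A'.
\]
The remaining part of $|v|^2$ is estimated in $L^1$. Since $\int(v,|v|^2)\dd\pi_Z=(0,3)$ and $\min\{a+b,(a+b)^2\}\le4a^2+2b$, we obtain
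\begin{equation}\label{eq:s2}
\sum_{n<n_0}\E\,\sfe(f_n)\le C_\alpha A'\log N+4\TT(A').
\end{equation}

By \eqref{eq:sample}, the energy bound and a finite net of Lipschitz functions, $\E\dist(\pi^M,\pi_Z)\le\eps_M$. Here $\eps_M$ depends only on $M$ and tends to zero as $M\to\infty$. The sequence $\dist(f_n,\mu)$ is a submartingale. Doob's inequality and \eqref{eq:ville} give
\begin{equation}\label{eq:s3}
\PP(\tau\le n_0)\le\delta^{-1}\big(\eps_M+\E\dist(\pi_Z,\mu)\big)+N^{-3}.
\end{equation}

\smallskip\noindent\emph{Step 3. The last $M$ particles.}
The two-particle marginal has relative entropy $b_0+b_1\le10\alpha$. By the entropy inequality,
\[
\E\log\frac1{|v_1-v_2|}\le C_\alpha,\qquad\PP\big((z_1,z_2)\notin\OO_R\big)\le\eps'_R,
\]
where $\eps'_R$ depends only on $R,\alpha,\beta$ and tends to zero as $R\to\infty$.

The function $\bar F:=F_{[N-2]}$ is the average of $F$ over the fibre of the last pair. Put $\mathcal E:=\E\log(F/\bar F)$. On $\OO_R$ we use \eqref{eq:Phi} and Lemma~\ref{lem:fibre}(ii). Off $\OO_R$ we use $F\le e^L$ and $\E\log_+(1/\bar F)\le1$. This gives
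\begin{equation}\label{eq:s4}
\mathcal E\le C_R\big(\sfd_{N-2}(F)+1\big)+\eps'_RL.
\end{equation}

Next, condition on $z_1,\dots,z_{N-3}$ and write $f=f_{N-3}$. The variable $z_{N-2}$ and the fibre coordinates of the last pair have the joint density $P:=f(z_{N-2})\,F/\bar F$. In these coordinates $v_{N-1}=u-v_{N-2}/2+r(v_{N-2})\omega$, where $u$ and the function $r$ are fixed by the conservation laws. By \eqref{eq:sph1}, the function
\[
Q:=|v_{N-1}-v_N|\,f(z_{N-2})^{5/6}f(z_{N-1})^{1/2}
\]
has integral at most $C$. Jensen's inequality gives $\E\log(Q/P)\le C$. Both $z_{N-2}$ and $z_{N-1}$ have conditional density $f$, so this reads
\[
\frac13\,\E\int f\log f\dd z\le C+\mathcal E+\E\log\frac1{|v_{N-1}-v_N|}.
\]
Since $\E\int f|v|^2=3$, it follows that $b_{N-3}\le3\mathcal E+C_\alpha$.

The lower bound in Lemma~\ref{lem:cond}(i) gives $\E\log\bar F\le\E\log G_{N-2}+C_\alpha$. The sequence $b_n$ is non-decreasing, so
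\begin{equation}\label{eq:s5}
H(F)=\mathcal E+\E\log\bar F\le\E\log G_{n_0}+3M\mathcal E+C_\alpha M.
\end{equation}

\smallskip\noindent\emph{Step 4. Choice of the parameters.}
We apply \eqref{eq:s1} and \eqref{eq:s2}--\eqref{eq:s5} to $F=F_t$ and average over $[0,T]$. By Theorem~\ref{theo:obs} and $H(F_0)\le L$, we have $\langle\sum_n\sfd_n+D\rangle_T\le5L/T$. Also $H(F_T)\le\langle H(F_t)\rangle_T$. Given $\eps>0$, Proposition~\ref{prop:weak} shows that for large $N,T$,
\[
H(F_T)\le\vartheta L+C_{\alpha,A,A',M,R}\log N,
\]
where
\begin{multline*}
\vartheta=\frac C{\log A}+C_A\Big(\frac1{\log A'}+\frac1{\sqrt M}+\eps_M\Big)+3M\eps'_R\\
+C_{A,M,R}\Big(\eps+\frac1T+\frac1N\Big).
\end{multline*}
We choose successively $A$, $A'$, $M$ and $R$ large, then $\eps$ small, and finally $T$ and $N_0$ large. This makes $\vartheta\le1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}

In this subsection the constants may depend on $\alpha$. For bounded $N$, \eqref{eq:main} follows from $H(F_t)\le\alpha N$. So let $N$ be large, and let $T$ be given by Proposition~\ref{prop:step} for $\alpha+1$.

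Let $F\le e^{\alpha N}$ be a symmetric probability density. We split it according to the value $j\le\alpha N+1$ of $\lceil\log_+F\rceil$. This gives $F=\sum_jp_jF^j$, with symmetric probability densities $F^j\le e^j/p_j$ and
\[
\sum_jj\,p_j\le H(F)+2.
\]
If $p_j\ge N^{-3}$, Proposition~\ref{prop:step} with $L=j+3\log N$ gives $H(P_TF^j)\le j/2+C\log N$. If $p_j<N^{-3}$, then $p_jH(P_TF^j)\le p_j(j+\log(1/p_j))\le CN^{-2}$. By convexity,
\[
H(P_TF)\le\tfrac12H(F)+C\log N.
\]
The hypotheses on $F$ are preserved by $P_T$, so we can iterate. Since $H(F_t)$ is non-increasing, \eqref{eq:main} holds with $\lambda=(\log2)/T$.\qed

\subsection{Proof of Corollary~\ref{cor:nl}}

\emph{Step 1. Initial data.}
Let $\bar v$ and $3\theta$ be the empirical mean and variance of $N$ velocities, and let $y\in[0,1)^3$ represent $\sum x_i$. The map
\[
(x_i,v_i)_i\longmapsto\big(x_i-y/N,\ (v_i-\bar v)/\sqrt\theta\big)_i
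\]
commutes with permutations and sends $\mu^{\otimes N}$ to $\sigma$.

Fix $\alpha>\alpha'>H(f_0|\mu)$. We condition $f_0^{\otimes N}$ on the event
\[
\prod_i\frac{f_0}\mu(z_i)\le e^{\alpha'N},\qquad\theta\ge\frac12,\qquad\frac1N\sum_i|v_i|^4\le1+\int f_0|v|^4,
\]
whose probability tends to one. For large $N$, the image of the conditioned law has a symmetric density $F_0^N\le2e^{\alpha'N}$. Its fourth moments are bounded, and its empirical measure tends to $f_0$ in probability.

\smallskip\noindent\emph{Step 2. The mean-field limit.}
This step is classical, cf.\ \cite{Po,Sz}. We have $|v'|^4+|v'_*|^4-|v|^4-|v_*|^4\le2|v|^2|v_*|^2$. With the energy constraint this gives $\frac{\rm d}{{\rm d}t}\E|v_1|^4\le C\,\E|v_1|^3$. So the fourth moments are locally bounded in time, uniformly in $N$.

For $\varphi\in C^1_c$, the process $\int\varphi\dd\pi_{Z_t}$ satisfies the weak form of \eqref{eq:boltz}, up to an error $O(t/N)$ and a martingale of variance $O(t/N)$. Its drift is bounded and weakly continuous on measures of bounded energy. The empirical processes are therefore tight. Their limit points are a.s. measure solutions of \eqref{eq:boltz}, issued from $f_0$, with locally integrable fourth moment.

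Let $d$ and $s$ be the difference and the sum of two such solutions, and let $\rho:=1+|v|^2$. Integration along characteristics and $\rho'+\rho'_*=\rho+\rho_*$ give
\[
\frac{\rm d}{{\rm d}t}\int\rho\,|d|\le\frac12\iint W\,(\rho'+\rho'_*+\rho_*-\rho)\,|d|\,s_*\le C\int\rho^{3/2}s\int\rho\,|d|.
\]
So the solution $f_t$ is unique, and the first marginal of $F^N_t$ tends weakly to $f_t$.

\smallskip\noindent\emph{Step 3. The entropy.}
By Lemma~\ref{lem:cond}(i)--(ii), the relative entropy of this marginal is
\[
b_0\le\frac{\E\log G_{N-2}}{N-2}\le\frac{H(F_t^N)+C\log N}{N-2}.
\]
We apply Theorem~\ref{theo:main}, use lower semicontinuity as $N\to\infty$, and then let $\alpha'\to H(f_0|\mu)$. This gives
\[
H(f_t|\mu)\le2e^{-\lambda(\alpha)t}H(f_0|\mu).
\]
After a time which depends only on $\alpha$ and $\beta$, we have $H(f_t|\mu)\le1$. Restarting from that time gives the rate $\lambda(2)$, which depends only on $\beta$.\qed

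\subsection{Necessity of the bound on the data and of the remainder}\label{sec:sharp}

Suppose that $\beta(y)=0$ for $|y|\ge1/4$, and fix $N$ and $t$. Choose a configuration in $\Omega_N$ in which all velocities are parallel to $e_1$, particles $2,\dots,N$ coincide, and $x_1-x_2=e_3/2$. All collision rates vanish along its free flight. Let $U$ be a small symmetric neighbourhood of its orbit under permutations. From any point of $U$, no collision occurs before time $t$ with probability at least $1/2$. Let $U_t$ be the image of $U$ under the free flight.

If $F_0=\one_U/\sigma(U)$, then $F_t\ge1/(2\sigma(U))$ on $U_t$, and so $H(F_t)\ge H(F_0)/2-2$. Since $H(F_0)$ can be arbitrarily large, \eqref{eq:main} fails without a bound on $F_0$.

If $F_0=1+3(\one_U-\sigma(U))\le4$, then $H(F_0)\le9\sigma(U)$ and $F_t\ge2$ on $U_t$. Hence $H(F_t)\ge\Phi(2|1)\sigma(U)\ge H(F_0)/25$. So \eqref{eq:main} fails without a remainder, even for fixed $N$ and uniformly bounded data.

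\subsection{Open questions}

The first question is to make the constants explicit. Theorem~\ref{theo:obs} is already quantitative, and compactness is used only in Proposition~\ref{prop:weak} and Lemma~\ref{lem:hell}. A second question is to replace the torus by a container with reflecting walls, where free flight no longer maps fibres to fibres.

The most important question is how $\lambda$ depends on the range of $\beta$. Theorem~\ref{theo:obs} relies on the bound $C\|\beta\|_\infty(1+|v|)$ for the collision frequency, which is lost when $\beta$ concentrates. For a fixed range, our result shows that vacuum, large velocities, lack of regularity and correlations between particles do not slow down the relaxation. It remains to decide whether concentration of mass at small spatial scales can do so.

\begin{thebibliography}{99}

\bibitem{BC} A.~V. Bobylev, C.~Cercignani. On the rate of entropy production for the Boltzmann equation. \emph{J. Stat. Phys.} 94 (1999).

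\bibitem{CCE} E.~A. Carlen, M.~C. Carvalho, A.~Einav. Entropy production inequalities for the Kac walk. arXiv:1608.00223.

\bibitem{CCLLV} E.~A. Carlen, M.~C. Carvalho, J.~Le~Roux, M.~Loss, C.~Villani. Entropy and chaos in the Kac model. \emph{Kinet. Relat. Models} 3 (2010).

\bibitem{CCL} E.~A. Carlen, M.~C. Carvalho, M.~Loss. Spectral gaps for reversible Markov processes with chaotic invariant measures: the Kac process with hard sphere collisions in three dimensions. \emph{Ann. Probab.} 48 (2020).

\bibitem{CC} E.~A. Carlen, D.~Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geom. Funct. Anal.} 19 (2009).

\bibitem{CIP} C.~Cercignani, R.~Illner, M.~Pulvirenti. \emph{The Mathematical Theory of Dilute Gases.} Springer, 1994.

\bibitem{DV} L.~Desvillettes, C.~Villani. On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation. \emph{Invent. Math.} 159 (2005).

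\bibitem{Ei} A.~Einav. A counter example to Cercignani's conjecture for the $d$ dimensional Kac model. arXiv:1204.6031.

\bibitem{GWX} F.~Gao, S.~Wang, X.~Xia. Villani's conjecture for Kac's walk. arXiv:2609.22675.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame, R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988).

\bibitem{GrM} C.~Graham, S.~M\'el\'eard. Stochastic particle approximations for generalized Boltzmann models and convergence estimates. \emph{Ann. Probab.} 25 (1997).

\bibitem{GMM} M.~P. Gualdani, S.~Mischler, C.~Mouhot. Factorization of non-symmetric operators and exponential $H$-theorem. \emph{M\'em. Soc. Math. Fr.} 153 (2017); arXiv:1006.5523.

\bibitem{Guo} Y.~Guo. The Vlasov--Poisson--Boltzmann system near Maxwellians. \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem{HL} D.~Han-Kwan, M.~L\'eautaud. Geometric analysis of the linear Boltzmann equation I. Trend to equilibrium. \emph{Ann. PDE} 1 (2015).

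\bibitem{Ha} A.~Haraux. Une remarque sur la stabilisation de certains syst\`emes du deuxi\`eme ordre en temps. \emph{Portugal. Math.} 46 (1989).

\bibitem{HJKLP} L.~He, J.-C. Jiang, J.-I. Kim, D.~Lee, S.~Park. A kinetic concentration criterion for large-data Boltzmann dynamics. arXiv:2610.12093.

\bibitem{Ja} E.~Janvresse. Spectral gap for Kac's model of Boltzmann equation. \emph{Ann. Probab.} 29 (2001).

\bibitem{Kac} M.~Kac. Foundations of kinetic theory. \emph{Proc. Third Berkeley Symposium}, vol.~III, 1956.

\bibitem{LP} M.~Lachowicz, M.~Pulvirenti. A stochastic system of particles modelling the Euler equations. \emph{Arch. Rational Mech. Anal.} 109 (1990).

\bibitem{Lee} D.~Lee. Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations. arXiv:2611.23902.

\bibitem{LY} S.~L. Lu, H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156 (1993).

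\bibitem{MM} S.~Mischler, C.~Mouhot. Kac's program in kinetic theory. \emph{Invent. Math.} 193 (2013).

\bibitem{MW} S.~Mischler, B.~Wennberg. On the spatially homogeneous Boltzmann equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 16 (1999).

\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19 (2008).

\bibitem{Mor} D.~Morgenstern. Analytical studies related to the Maxwell--Boltzmann equation. \emph{J. Rational Mech. Anal.} 4 (1955).

\bibitem{Mou} C.~Mouhot. Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials. \emph{Comm. Math. Phys.} 261 (2006).

\bibitem{Ob} D.~M. Oberlin. Operators interpolating between Riesz potentials and maximal operators. \emph{Illinois J. Math.} 33 (1989).

\bibitem{OAI} OpenAI. Nonuniqueness with local conservation for the hard-sphere Boltzmann equation. Preprint, October 2026, github.com/openai/math.

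\bibitem{Po} A.~Ya. Povzner. On the Boltzmann equation in the kinetic theory of gases. \emph{Mat. Sb.} 58 (1962).

\bibitem{RT} P.~Raghavendra, N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{Proc. SODA}, 2012.

\bibitem{Sz} A.-S. Sznitman. \'Equations de type de Boltzmann, spatialement homog\`enes. \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984).

\end{thebibliography}

\end{document}
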